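\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,lmodern,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmn}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\F{\mathbb{F}}\def\A{\mathbb{A}}
\def\T{\mathbb{T}}\def\bG{\mathbf{G}}\def\sT{\mathsf{T}}
\def\cO{\mathcal{O}}\def\cZ{\mathcal{Z}}\def\cE{\mathcal{E}}\def\cN{\mathcal{N}}
\def\cG{\mathcal{G}}\def\m{\mathfrak{m}}\def\n{\mathfrak{n}}\def\p{\mathfrak{p}}
\def\g{\mathfrak{g}}\def\rbar{\overline{\rho}}\def\Hb{\overline{H}}\def\Pb{\overline{\Pi}}
\def\Fpbar{\overline{\F}_p}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Ind}{Ind}
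\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Art}{Art}\DeclareMathOperator{\diag}{diag}

\title{A decomposition of mod $p$ Hecke eigenspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L/\Q_p$ be a finite extension, and let $\pi$ be the representation of $\GL_n(L)$ on a Hecke eigenspace in the mod $p$ cohomology of a Harris--Taylor Shimura variety. Under hypotheses of Taylor--Wiles type we show that a direct sum decomposition of the local Galois representation forces a direct sum decomposition of $\pi$. We obtain as many non-zero summands as Breuil, Herzig, Hu, Morra and Schraen have conjectured, for every $n$. The same method decomposes the mod $p$ Jacquet--Langlands representation of a quaternion algebra over an unramified field $L\neq\Q_p$.
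\end{abstract}

\maketitle

\section{Introduction}

Let $L/\Q_p$ be an extension of degree $d$. The candidates for a mod $p$ local Langlands correspondence for $\GL_n(L)$ are the Hecke eigenspaces $\pi$ in the mod $p$ cohomology of unitary groups. Scholze's functor \cite{Sch} carries them to representations of the units of a division algebra. For $\GL_2(\Q_p)$, Ludwig \cite{Lu} proved that this functor is concentrated in degree one on irreducible principal series, and she drew consequences for the mod $p$ Jacquet--Langlands correspondence from the expected list of constituents of $\pi$. For other groups this list is the main unknown.

Breuil, Herzig, Hu, Morra and Schraen have made a precise conjecture about it \cite[\S1.2]{BHH2}. Suppose that the local Galois representation is a direct sum
\[\rbar|_{\Gamma_L}=\rbar_1\oplus\dots\oplus\rbar_b,\qquad \dim\rbar_i=n_i,\]
and put
\begin{equation}\label{zonotope}
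\cZ=\Big\{\sum_{i<j}m_{ij}(e_i-e_j)\ :\ m_{ij}\in\Z,\ 0\le m_{ij}\le d\,n_in_j\Big\}\subset\Z^b,\qquad N=\#\cZ .
\end{equation}
When $L$ is unramified and the $\rbar_i$ are irreducible and generic, their conjecture says that $\pi$ is, up to a multiplicity, a direct sum of $N$ irreducible representations (see Remark \ref{compare}). The number $N$ is large. For a sum of characters it is $d+1$ if $n=2$ and $3d^2+3d+1$ if $n=3$. It is $38$ for $\GL_4(\Q_p)$ and $291$ for $\GL_5(\Q_p)$. Only $n!$ of these summands should be principal series.

We prove that a decomposition with this many terms exists. We work with Harris--Taylor Shimura varieties, and in this introduction we suppose that $p$ is inert in the totally real field. Let $p>\max(n,5)$. We assume that $\rbar$ has large image (H1) and that its local deformation problems are unobstructed (H2). We also assume that some automorphic crystalline component contains a split lift (H3). This last condition holds automatically in Fontaine--Laffaille weights. The $\rbar_i$ need not be irreducible or distinct, and $L$ may be ramified.

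\begin{thmn}[\ref{mainthm}]
Assume {\rm(H1)--(H3)}. Then $\pi\otimes\Fpbar$ has length at least $N$. If $p>dn^2/4$, it is a direct sum of $N$ non-zero subrepresentations.
\end{thmn}

The decomposition lifts to the Banach space representations in completed cohomology whose Galois representation is split at $p$ (Corollary \ref{banach}). There is also a result on the other side of Scholze's functor.

\begin{thmn}[\ref{quat}]
Let $L$ be unramified and let $D$ be the quaternion division algebra over $L$. Let $\pi$ be the representation of $D^*$ on a Hecke eigenspace satisfying {\rm(H1)} and {\rm(H2)}, with $\rbar|_{\Gamma_L}$ split and generic. Suppose that $\pi$ contains a character of $\cO_D^*$ whose cuspidal type has at most two Serre weights in common with $\rbar|_{\Gamma_L}$, and that the central character is lifted accordingly. Then $\pi\otimes\Fpbar$ is a direct sum of $\min(d,p)$ non-zero subrepresentations.
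\end{thmn}

The decompositions come from an operator. The torus of block scalar matrices centralizes $\rbar|_{\Gamma_L}$, so it acts on the local lifting ring. It does not centralize the global representation $\rbar$, so it has no evident action on automorphic forms. We show that its vector fields nevertheless lift to the patched module $M_\infty$, which is a module over the patched deformation ring $R_\infty$.

\begin{thmn}[\ref{nabla}]
Let $\xi$ be a derivation of $R_\infty$ along which the local Galois representations are constant up to conjugation. Then there is a $\GL_n(L)$-equivariant map $\nabla:M_\infty\to M_\infty$ with $\nabla(fm)=f\nabla(m)+\xi(f)m$.
\end{thmn}

The argument has three steps. First we show that $M_\infty$ is flat over $R_\infty$. The second and main step is the construction of $\nabla$. The first Chern class of the Shimura variety gives a global Galois cohomology class with values in the self-extensions of completed cohomology. We pair it with the cocycle of $\xi$, and we compute the local invariants at the Taylor--Wiles places on the ordinary locus. Their sum is the obstruction to the existence of $\nabla$, and it vanishes by global reciprocity. In the third step we locate eigenvalues of $\nabla$ on $\pi$, using the Koszul complex of a crystalline lifting ring. The set $\cZ$ appears as the set of weights of an exterior algebra.

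Let us compare with earlier work. For $\GL_2(\Q_p)$ the splitting goes back to Breuil and Emerton \cite{BE}. For $n=2$, $L$ unramified and $\rbar$ generic, it is shown in \cite{BHH2,BHH3} that two principal series split off, and that the length is at most $d+1$ in the multiplicity one case. For $n\geq3$ the principal series part was studied by Breuil and Herzig \cite{BH}. We are not aware of an earlier construction of the remaining summands.

Two of our tools have clear ancestors. The Galois cohomology class is an analogue of the classes of Flach \cite{Fl}, which Mazur organized into a derivation of the Hecke algebra (see \cite{We}). Flatness was reduced to a bound on Gelfand--Kirillov dimension by Gee and Newton \cite{GN}, and for $n=2$ this bound is known in generic cases \cite{BHH1,DL}. Lacking a reference in our generality, we include a proof. It combines the infinitesimal characters of \cite{DPS}, Sorgdrager's idea of taking symbols of Casimir elements at several radii \cite{So}, and Laumon's isotropy argument \cite{La}.

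We do not prove that the summands are irreducible, and non-split extensions contribute nothing to our count. Note also that the conjecture of \cite{BHH2} is formulated for definite unitary groups, with the expectation that the global setting does not matter. Our proof needs a Shimura variety of positive dimension.

Section 2 fixes the setting and proves flatness. Section 3 constructs $\nabla$, and Section 4 deduces the decompositions.

\subsection{Notation}
We fix $n\ge2$ and a prime $p>\max(n,5)$, and put $\nu=n(n-1)/2$. The coefficient field $E/\Q_p$ is finite, with ring of integers $\cO$, uniformizer $\varpi$ and residue field $k$. We enlarge it when convenient. Pontryagin duals are written $(\cdot)^\vee$ and absolute Galois groups are written $\Gamma_F$. At a place $w$ we have the decomposition group $\Gamma_w$, the Weil group $W_w$ and the reciprocity map $\Art$.

\section{Background on completed cohomology and patching}

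\subsection{Harris--Taylor Shimura varieties}\label{setting}
Let $F=F^+\mathcal K$, where $F^+$ is totally real of degree $\delta$ and $\mathcal K$ is an imaginary quadratic field in which $p$ splits. We assume $\mu_p\not\subset F$. As in \cite[I.7]{HT}, let $\bG/\Q$ be a unitary similitude group attached to a division algebra $B$ of dimension $n^2$ over its centre $F$, of signature $(1,n-1)$ at one real place and $(0,n)$ at the others. Let $Z$ be its centre. The Shimura varieties $X_U$ are smooth and projective of dimension $n-1$ over $F$. If $\ell=uu^c$ splits in $\mathcal K$, the choice of $u$ identifies
\begin{equation}\label{splitgroup}
\bG(\Q_\ell)=\Q_\ell^*\times\prod_{w|u}(B_w^{\mathrm{op}})^* .
\end{equation}
We make this choice for $\ell=p$ and reserve the letter $v$ for the places in the product. We assume that $B_v$ is split for all $v$, unless $n=2$. Put $G=\bG(\Q_p)$ and let $K_p\subset G$ be the standard maximal compact subgroup.

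Fix a tame level $U^p$ with neat image in the adjoint group, and a finite set $S\ni p$ of primes outside which all data are unramified. Fix a continuous character $\zeta:Z(\A_f)/Z(\Q)\to\cO^*$, and a maximal ideal $\m$ of the Hecke algebra away from $S$, with Galois representation $\rbar:\Gamma_F\to\GL_n(k)$. Let $H$ be the $\zeta$-eigenspace in
\[\varinjlim_{U_p}H^{n-1}(X_{U^pU_p,\overline F},E/\cO)_\m .\]
Throughout the article we assume that $H\ne0$ and that the following hold.
\begin{itemize}
\item[(H1)] $\SL_n(k')\subset\rbar(\Gamma_F)\subset k^*\GL_n(k')$ for a subfield $k'\subset k$.
\item[(H2)] Every place $w$ of $F$ above $S$ is split over $F^+$. Moreover either $H^2(F_w,\ad^0\rbar)=0$, or $w\nmid p$, $B_w$ is split and $U^p\supset\GL_n(\cO_{F_w})$.
\end{itemize}

We recall two known facts. By (H1) the ideal $\m$ is generic. So at every level the mod $p$ cohomology localized at $\m$ vanishes outside degree $n-1$ \cite{Bo19}. It follows that the localized integral cohomology of a finite \'etale Galois cover in the tower is projective over the group ring.

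Next let $R$ be the universal ring of polarized deformations $\rho$ of $\rbar$ which have the determinant prescribed by $\zeta$, and which are unramified outside $S$ and at the places where the second alternative of (H2) is used. Then $R$ acts on $H$, and
\begin{equation}\label{typic}
H=r\otimes_R\Pi ,
\end{equation}
where $r$ is the twist of $\rho^\vee$ by a fixed character and $\Pi$ is an admissible $R[G]$-module. Indeed, the Eichler--Shimura relation \cite{Wu} and \cite{BLR} give the corresponding statement for rational cohomology at finite level. It passes to lattices and to $H$ by \cite[\S5]{Sch}. We put
\[M=\Pi^\vee,\qquad \pi=\Pi[\m].\]
If $B_v$ is a quaternion division algebra, the curves $X_U$ are $p$-adically uniformized, and $\pi$ is the mod $p$ Jacquet--Langlands representation that occurs in Scholze's functor (cf.\ \cite[\S\S6--7]{Sch}).

\subsection{The patched module}
A \emph{Taylor--Wiles set of level $s$} is a finite set $Q$ of places $w$ of $F$ of degree one, above distinct primes $\ell\notin S$ with $\ell\equiv1\bmod p^s$, such that $\rbar(\mathrm{Frob}_w)$ has $n$ distinct eigenvalues in $k$. For $w\in Q$ let $T_w\subset\bG(\Q_\ell)$ be generated by $Z(\Q_\ell)$ and the diagonal torus of $\GL_n(F_w)$. Let $\sT$ be the product of the quotients of the $T_w$ by their maximal pro-$\ell$ subgroups. It is finitely generated, and $\sT/p^s$ is free over $\Z/p^s$. An ordering of the Satake parameters of $\m$ defines a maximal ideal $\n\subset\cO[\sT]$.

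We define $H_Q$ like $H$, except that we pass to infinite level at $Q$, take Jacquet modules for the Borel subgroups and invariants under the pro-$\ell$ subgroups of the $T_w$, and localize at $\n$. This is the usual direct summand of the cohomology at pro-$\ell$ Iwahori level. As in (\ref{typic}) we have $H_Q=r\otimes_{R_Q}\Pi_Q$, where $R_Q$ allows ramification at $Q$. Put $M_Q=\Pi_Q^\vee$. A superscript $\square$ indicates framings above $S$. We write $R_w$ for the local lifting rings, one for each place of $F^+$ above $S$. They are formally smooth by (H2).

\begin{prop}\label{patch}
There are Taylor--Wiles sets $Q_s$ of level $s\geq1$, a power series ring $R_\infty$ over $\widehat\bigotimes_wR_w$ with maximal ideal $\m_\infty$, and surjections of $\widehat\bigotimes_wR_w$-algebras from $R_\infty$ to $R_{Q_s}^\square$ and to $R^\square$, with the following properties.
\begin{enumerate}
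\item The tangent space of $R_{Q_s}/\varpi$ injects into $\bigoplus_{w\in Q_s}H^1(F_w,\ad^0\rbar)$.
\item There is a compact $R_\infty[G]$-module $M_\infty$ with $M_\infty\otimes_{R_\infty}R^\square=M^\square$. For $j\ge1$ and $K\subset G$ compact open, $(M_\infty/\m_\infty^j)_K$ is the limit of the $(M_{Q_s}^\square/\m_\infty^j)_K$ along a fixed non-principal ultrafilter.
\item There is a local map $S_\infty\to R_\infty$ from a power series ring over $\cO$, with $\dim R_\infty-\dim S_\infty=\delta(n^2-1-\nu)$, such that $M_\infty$ is finitely generated and projective among $S_\infty[[K_p]]$-modules with its central character.
\item Let $\sigma$ be a $K_p$-lattice in an irreducible algebraic representation, or a tame cuspidal type, with central character $\zeta$. Let $J_\sigma\subset R_\infty$ be the ideal defined by the corresponding potentially crystalline lifting rings \cite{Ki}. Then $M_\infty(\sigma)=(M_\infty\otimes\sigma)_{K_p}$ is zero or a maximal Cohen--Macaulay module over $R_\infty/J_\sigma$.
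\end{enumerate}
\end{prop}
\begin{proof}
Apart from (1), this is the construction of \cite[\S\S2 and 4]{CEG} with fixed determinant, in the form given in \cite[\S9]{Sch} and \cite{GN}. Its automorphic input is the projectivity recalled above, together with the comparison of $M_Q$ and $M$ in \cite[\S6]{KT}.

For the Galois input, the group $\SL_n(k')$ acts irreducibly on $\ad^0\rbar$ and has no $H^1$ with these coefficients. So the argument of \cite[Prop.\ 2.5.9]{CHT} applies to $\ad^0\rbar$ as well as to $\ad^0\rbar(1)$. Given a non-zero class over $F^+$ unramified outside $S$, it produces a Taylor--Wiles place of level $s$ at which the class is non-zero. For $\ad^0\rbar(1)$ this kills the dual Selmer group as usual. For $\ad^0\rbar$ it gives (1), because a class which is trivial at $Q_s$ is unramified there.
\end{proof}

\subsection{Some auxiliary varieties}
Here we work over $\Fpbar$. Call $(Y,Y')\in\mathfrak{gl}_n^2$ a \emph{nilpotent pencil} if every linear combination of $Y$ and $Y'$ is nilpotent.

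\begin{lem}\label{pencil}
Let $O,O'$ be nilpotent orbits. The nilpotent pencils in $O\times O'$ form a variety of dimension at most $\nu+\frac12(\dim O+\dim O')$.
\end{lem}
\begin{proof}
Let $V$ be a smooth irreducible variety and $\phi:V\to\mathfrak{gl}_n$ a morphism. Suppose we have a family of partial flags over $V$ such that $\phi$ lies in the nilradicals of their stabilizers. This is a map from $V$ to the cotangent bundle of a flag variety. Let $\lambda(\phi)$ be the pullback of the Liouville form.

The form $\lambda(\phi)$ does not depend on the flags. Indeed, two families have constant relative position on a dense open subset of $V$. Intersections of parabolic subgroups are smooth, so on this subset a tangent vector moves both flags by one and the same element $x\in\mathfrak{gl}_n$. Both forms take the value $\tr(\phi x)$ on it.

The flag of kernels of powers identifies a nilpotent orbit with an open subset of a cotangent bundle. Hence $d\lambda$ is a symplectic form on each orbit.

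Now let $V\subset O\times O'$ be a smooth irreducible subvariety of nilpotent pencils. After shrinking $V$, the generic flag of kernels of the powers of $yY+y'Y'$ extends to a morphism on $V\times\mathbb P^1$. Therefore $\lambda(yY+y'Y')$ is a section of $\Omega^1_V\boxtimes\cO(1)$, that is, it is linear in $(y,y')$. In particular
\[\lambda(Y+Y')=\lambda(Y)+\lambda(Y').\]
Shrinking again, $Y+Y'$ lies in a single orbit $O''$. Then $V$ is an isotropic subvariety of $O\times O'\times O''$, with the sign of the last form reversed. As $\dim O''\le2\nu$, the lemma follows.
\end{proof}

Let $q$ be a power of $p$, and write $Y^{(q)}$ for the entrywise $q$-th power of $Y$.

\begin{lem}\label{chain}
Let $\mathcal Y$ be the variety of tuples $(Y_0,\dots,Y_d)$ such that $Y_d=Y_0^{(q)}$ and each $(Y_t,Y_{t+1})$ is a nilpotent pencil. Then $\dim\mathcal Y\le d\nu$.
\end{lem}
\begin{proof}
Fix orbits $O_0,\dots,O_d=O_0$ and let $\mathcal Y'\subset\mathcal Y$ be the locus where $Y_t\in O_t$. Define $\mathcal C$ like $\mathcal Y'$, without the condition $Y_d=Y_0^{(q)}$. By Lemma \ref{pencil} and homogeneity, once $Y_t$ is fixed, $Y_{t+1}$ varies in dimension at most $\nu+\frac12(\dim O_{t+1}-\dim O_t)$. So $\dim\mathcal C\le\dim O_0+d\nu$.

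Consider the conjugation map $\GL_n\times\mathcal Y'\to\mathcal C$. A point of the fibre over $(W_t)$ is determined by its component $g\in\GL_n$, and $g(g^{(q)})^{-1}$ must conjugate $W_0^{(q)}$ to $W_d$. The Lang map has finite fibres, so this fibre has dimension at most $n^2-\dim O_0$. Hence $\dim\mathcal Y'\le d\nu$.
\end{proof}

\subsection{Flatness}

\begin{prop}\label{GK}
The Gelfand--Kirillov dimension of $\pi$ is at most $\delta\nu$.
\end{prop}
\begin{proof}
Let $\g_v$ be the set of elements of reduced trace zero in the maximal order of $B_v^{\mathrm{op}}$, filtered by the powers of the radical. Multiplication by $p$ shifts this filtration by some integer $e_v$. Choose a $\Z_p$-basis $(a_l)$ of $\bigoplus_v\g_v$ in which each $a_l$ lies in one $\g_v$ and has a level $j_l\in[0,e_v)$, so that the elements of level $j$ reduce to an $\F_p$-basis of $\gr^j\g_v$. Put
\[K=\exp\Big(p^2\bigoplus_v\g_v\Big),\qquad b_l=\exp(p^2a_l)-1\in\cO[[K]].\]
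The module $M$ is finitely generated over $\cO[[K]]$ and has no $p$-torsion. Choose a surjection from $A=\cO[[z_1,\dots,z_g]]$ onto the Hecke algebra of the completed cohomology localized at $\m$, with no central character imposed. Then $\pi^\vee=M/(\varpi,z)$.

\emph{Step 1: Casimir elements.} Fix $v$ and an isometric embedding $\tau:B_v^{\mathrm{op}}\to M_n(E)$. Let $(a_l^*)$ be the basis of $\g_v[1/p]$ which is dual to the $a_l\in\g_v$ for the trace form to $\Q_p$. Put
\[\mathbf X=\sum_{a_l\in\g_v}\tau(a_l^*)\log(1+b_l),\qquad c_m=\tr(\mathbf X^m)\quad(2\le m\le n).\]
The $c_m$ are central in the enveloping algebra, which lies in the distribution algebra $D(K)$. On an algebraic representation $c_m$ acts by a fixed symmetric polynomial in the corresponding $\tau$-Hodge--Tate weights. Applying this polynomial to the Sen weights of the Hecke algebra valued Galois representation gives a rigid function. We extend it to a function $f_m$ on the open polydisc with coordinates $z$. Then
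\begin{equation}\label{infchar}
c_m-f_m\ \text{ annihilates }\ D(K)\otimes_{\cO[[K]]}M .
\end{equation}
This is the argument of \cite{DPS}. Before the central character is imposed, the completed cohomology restricted to a small open subgroup of $G$ is a finite sum of copies of the space of continuous functions. So its locally algebraic vectors are dense in its locally analytic vectors. They are sums of classical eigenvectors, and these are killed by $c_m-f_m$. The module in (\ref{infchar}) is a quotient of the dual of the locally analytic vectors.

\emph{Step 2: filtrations.} Write $M=A[[K]]^{\oplus e}/\cN$, and give $b_l$ the weight $\omega_l=p^{j_l/e_v}$. For $\alpha,\beta>0$ consider the Gauss valuation on $A[[K]]$ with
\[\val(p)=1,\qquad\val(z_i)=\alpha,\qquad\val(b_l)=\beta\omega_l .\]
Commutators in $K$ are $p^2$-th powers and $1\le\omega_l<p$. So for small $\beta$ this valuation is multiplicative, and its graded ring is the polynomial ring $k[\varpi,z,b]$.

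Modulo $\varpi$ we also order monomials lexicographically, first by degree in $z$ and then by weight in $b$. The lowest terms of the elements of $\cN/\varpi\cN$ span a bigraded submodule $\cN_0\subset k[z,b]^{\oplus e}$, which is independent of $\alpha$ and $\beta$. We claim that
\begin{equation}\label{grN}
\gr\cN=k[\varpi]\otimes_k\cN_0
\end{equation}
if $\alpha$ is small and $\beta$ is small in terms of $\alpha$.

Choose finitely many $u_i\in\cN$ whose reductions have lowest terms generating $\cN_0$. For such $\alpha$ and $\beta$, these lowest terms are the symbols of the $u_i$. Choose a bigraded complement $C$ of $\cN_0$, and let $\widetilde C$ be the closed $\cO$-span of homogeneous lifts of a basis of $C$. By successive approximation, any $u\in\cN$ can be written as $\sum g_iu_i+u'$ with $\val(g_iu_i)\ge\val(u)$ and $u'\in\widetilde C\cap\cN$. Suppose $u'\ne0$. As $M$ has no $p$-torsion, we can divide $u'$ by a power of $\varpi$ to get an element of $\widetilde C\cap\cN$ with non-zero reduction. Its lowest term lies in $C\cap\cN_0=0$, which is absurd. This proves (\ref{grN}). We now fix $\alpha$.

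\emph{Step 3: symbols.} Up to a common constant, $\tau(a_l^*)$ has valuation $-j_l/e_v$. Put $t=j_l+ie_v$. Up to the same constant, the term $\tau(a_l^*)b_l^{p^i}/p^i$ of $\mathbf X$ then has valuation
\[-t/e_v+\beta p^{t/e_v}.\]
The remaining terms of the logarithm cannot contribute to the symbol. Let $Y_t\in M_n(k[b])$ be the sum of the symbols of the terms of index $t$, with the power of $\varpi$ removed.

The displayed function of $t$ is strictly convex. So for each large $t$ there is a $\beta_t$ for which the minimum is attained exactly at $t$ and $t+1$. As $t\to\infty$ we have $\beta_t\to0$, and the minimum tends to $-\infty$. But $\val(f_m)$ does not depend on $\beta$. Hence for large $t$ the lowest part of $c_m-f_m$ is, up to a unit, $\tr((Y_t+yY_{t+1})^m)$, where $y\in k[\varpi^{\pm1}]$ is homogeneous of non-zero degree.

By (\ref{infchar}), $c_m-f_m$ maps the basis of $A[[K]]^{\oplus e}$ into the closure of $\cN[1/p]$ for $\val$. By (\ref{grN}), each coefficient of $\tr((Y_t+yY_{t+1})^m)$, viewed as a polynomial in $y$, therefore kills $k[z,b]^{\oplus e}/\cN_0$. The part of degree zero in $z$ of this module is $\gr\pi^\vee$. Since $p>n$, we conclude that $(Y_t,Y_{t+1})$ is a nilpotent pencil at every point of the support of $\gr\pi^\vee$, for all large $t$.

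\emph{Step 4: dimensions.} Let $d=[F_v:\Q_p]$ and let $\F_q$ be the residue field of $F_v$. The trace form is perfect on graded pieces. So the leading coefficients $A_l$ of the $\tau(a_l^*)$ with $j_l=j$ form an $\F_p$-basis of the image of a graded piece of $\g_v[1/p]$, and $Y_{j+ie_v}=\sum_{j_l=j}A_lb_l^{p^i}$.

Suppose that $B_v$ is split. After rescaling, these $A_l$ are an $\F_p$-basis of $\mathfrak{sl}_n(\F_q)$. Then $Y_{t+d}=Y_t^{(q)}$. By the non-vanishing of Moore determinants, any $d$ consecutive $Y_t$ determine the coordinates $b_l$ belonging to $v$. By Lemma \ref{chain} these coordinates range over a variety of dimension at most $d\nu$.

Suppose that $n=2$ and $B_v$ is a division algebra. Then the $Y_t$ are alternately diagonal and antidiagonal, and any $2d$ consecutive ones determine the $b_l$. A nilpotent diagonal matrix is zero, and the nilpotent antidiagonal matrices form two lines. So the bound is again $d=d\nu$. Summing over $v$ proves the proposition.
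\end{proof}

\begin{cor}\label{flat}
The module $M_\infty$ is faithfully flat over $R_\infty$.
\end{cor}
\begin{proof}
By Proposition \ref{patch}(3) and \cite[Appendix A]{GN}, $M_\infty$ is a Cohen--Macaulay $R_\infty[[K]]$-module of grade $\delta(n^2-1-\nu)$. By Proposition \ref{GK}, its fibre $\pi^\vee\ne0$ has at least this grade over $k[[K]]$. A Cohen--Macaulay module with this property over a regular base is flat \cite[Prop.\ A.30]{GN}.
\end{proof}

\section{The operator $\nabla$}

\subsection{The Chern class}
Until Section \ref{limit} we fix $s$ and $Q=Q_s$. Put
\[\Hb=H_Q[p^s],\qquad\Pb=\Pi_Q[p^s],\qquad\Lambda=(\cO/p^s)[\sT],\]
and let $\T$ be the image of $R_Q$ in $\End(\Pb)$. Thus $\Hb=r\otimes_\T\Pb$. For a Galois or Weil group $\Gamma$, let $\mathcal D(\Gamma)$ be the bounded below derived category of $\Lambda[G]$-modules with a commuting smooth action of $\Gamma$. Here $G$ is regarded as an abstract group.

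By neatness, the maps $X_U\to X_U/Z(\A_f)$ are finite \'etale. On the tower of these quotients, $\zeta$ defines an equivariant local system $\mathcal L$ of $\cO/p^s$-modules. The tangent bundle is equivariant for $\Gamma_F\times\bG(\A_f)$, and its first Chern class is an equivariant morphism $\mathcal L\to\mathcal L(1)[2]$. We take derived global sections at infinite level at $p$ and $Q$, and apply the exact functors which define $H_Q$. The result has cohomology in degree $n-1$ only. So we obtain a morphism
\[h:\Hb\longrightarrow\Hb(1)[2]\quad\text{in }\mathcal D(\Gamma_F).\]

\begin{lem}\label{unram}
Let $w$ be a finite place of $F$ which is not above $S$ and not in $Q\cup Q^c$. Then the restriction of $h$ to the inertia group at $w$ is inflated from the trivial group.
\end{lem}
\begin{proof}
The tower has smooth proper models over $\cO_{F_w}$ with \'etale transition maps. The group action, the Hecke correspondences, $\mathcal L$ and the tangent bundle extend to them. This includes the places sharing their residue characteristic with a place of $Q$, by \cite[III.4]{HT}. Now apply smooth and proper base change.
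\end{proof}

\subsection{The ordinary locus}
Let $w\in Q\cup Q^c$, so that $F_w=\Q_\ell$ contains $\mu_{p^s}$. We use the coordinates (\ref{splitgroup}) attached to the place of $\mathcal K$ below $w$. With dual bases at $w$ and $w^c$, we have $T_w=T_{w^c}$ as subgroups of $\bG(\Q_\ell)$. Let $\alpha_i:\Q_\ell^*\to T_w$ be the $i$-th diagonal cocharacter of $\GL_n(F_w)$. Let $\theta_i:T_w\to\Q_\ell^*$ be the character
\[\theta_i(t)=t_i^n/(t_1\cdots t_n),\]
which is trivial on the centre. For a homomorphism $\theta:T_w\times W_w\to\Q_\ell^*$, let $\partial\theta\in H^2(T_w\times W_w,\mu_{p^s})$ be its boundary for the Kummer sequence of $\overline\Q_\ell^{\,*}$. It defines a class on $\sT\times W_w$.

\begin{prop}\label{local}
There are signs $\epsilon,\epsilon'$, independent of $w\in Q\cup Q^c$, for which the following holds. The restriction of $r$ to $\Gamma_w$ is a sum of residually distinct characters $r_1,\dots,r_n$ with values in $\T^*$. They can be numbered so that on $\Hb_i=r_i\otimes\Pb$:
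\begin{enumerate}
\item $W_w$ acts through a homomorphism $m_i:W_w\to T_w$ which agrees with $\alpha_i^\epsilon\circ\Art^{-1}$ modulo the centre;
\item the image of $h$ in $\mathcal D(W_w)$ is the cup product with $\partial(\theta_i^{\epsilon'}\chi)$, where $\chi$ is a power of the $\ell$-adic cyclotomic character.
\end{enumerate}
\end{prop}
\begin{proof}
We use the integral models with Drinfeld level structure of \cite[III.4, IV.1, IV.2]{HT}. They carry a one-dimensional $\ell$-divisible group $\cG$ of height $n$. Their construction is the same at every place of $F$ above a prime that splits in $\mathcal K$, and in particular at $w$ and at $w^c$. The signs below record only the conventions for the group actions, so they do not depend on $w$. As $\ell\equiv1\bmod p^s$, all modulus characters are trivial.

\emph{The non-ordinary strata do not contribute.} Consider the stratum on which the connected part $\cG^0$ has height $g\ge2$. Its compactly supported cohomology, with coefficients in a sheaf of nearby cycles, is induced from the stabilizer of $\Q_\ell^g\subset\Q_\ell^n$. The inducing representation is the cohomology of the locus where $\Q_\ell^g$ corresponds to $\cG^0$. The group $\SL_g(\Q_\ell)$ fixes each point of this locus, and it acts on the stalk as on the cohomology of the Lubin--Tate tower of height $g$.

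This cohomology is torsion free \cite{Bo23}. In characteristic zero, its irreducible subquotients with non-zero Jacquet module for the Borel subgroup have the cuspidal support of a twist of the Steinberg representation \cite{Bo09}. So $\diag(\ell,\ell^{-1},1,\dots,1)$ acts on the Jacquet module with eigenvalues which are powers of $\ell$. Modulo $p^s$ it therefore acts locally unipotently. By the geometric lemma, the Jacquet module of the cohomology of the stratum has a finite filtration, on each graded piece of which some $\alpha_i(\ell)\alpha_j(\ell)^{-1}$ with $i\ne j$ is locally unipotent. The Satake parameters are distinct, so the localization at $\n$ is zero.

\emph{The ordinary stratum.} Its contribution is $\Ind_P^{\GL_n(\Q_\ell)}C$, where $P$ is the stabilizer of the first coordinate line. Here $C$ is the compactly supported cohomology complex, with coefficients in nearby cycles, of the locus where this line is $V_\ell\cG^0$. It computes the cohomology of an Igusa variety. By the description of the Weil group action in \cite[IV.1, IV.2]{HT}, an element $\gamma\in W_w$ acts on the cohomology of $C$ as
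\begin{equation}\label{congruence}
\diag(\Art^{-1}(\gamma)^\epsilon,1,\dots,1)
\end{equation}
times a central element depending multiplicatively on $\gamma$.

The Kodaira--Spencer map identifies the tangent bundle with $\Hom(\omega_{\cG^\vee},\mathrm{Lie}\,\cG)$. On the tube of the ordinary locus this is
\[\Hom\big(V_\ell(\cG/\cG^0),V_\ell\cG^0(-1)\big)\otimes_{\Q_\ell}\cO_X ,\]
compatibly with quasi-isogenies. On the tube of our locus, the level structure trivializes the determinant of this bundle. The group $P\times\Gamma_w$ acts on the trivialization through the product of $g\mapsto(g_{11}^n/\det g)^{\pm1}$ and a power of the cyclotomic character. So the Chern class acts on $C$ as the cup product with the Kummer boundary of a character of this form.

\emph{Separating the pieces.} By the geometric lemma, the Jacquet module of $\Ind_P^{\GL_n}C$ has a functorial filtration with graded pieces $\Phi_1(C),\dots,\Phi_n(C)$. The exact functor $\Phi_i$ takes coinvariants under a unipotent subgroup of $P$, and conjugates the torus action by a permutation which moves the $i$-th entry to the first. It commutes with tensoring by representations inflated along $g_{11}^n/\det g$. So the Chern class acts on $\Phi_i(C)$ as the cup product in (2).

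By (\ref{congruence}), $W_w$ acts on the cohomology of $\Phi_i(C)_\n$ as in (1). All its constituents are then one unramified character $\bar r_i$, and the $\bar r_i$ are distinct. Since $\ell\equiv1\bmod p$, the kernel of the maximal pro-$p$ quotient of $\Gamma_w$ has order prime to $p$, and the $\bar r_i$ remain distinct on it. Taking the $\bar r_i$-isotypic part for this kernel is an exact functor. It kills $\Phi_j(C)_\n$ for $j\ne i$, so it identifies $\Hb_i$ with $\Phi_i(C)_\n$, localized at $\m$ and shifted, compatibly with the Chern class.
\end{proof}

The images of the $m_i$ and the centre generate $T_w$. So by (1), $\sT$ acts on $\Pb$ through a character
\[\psi:\sT\to\T^*\quad\text{with}\quad r_i=\psi\circ m_i .\]
By Proposition \ref{patch}(1), the values of the $r_i$ generate $\T$ topologically. Hence $\T=\psi(\Lambda)+\n^j\T$ for all $j$, and $\n\T$ is the maximal ideal of $\T$.

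\subsection{A reciprocity law}

\begin{thm}\label{reciprocity}
Let $\T\to A$ be a local homomorphism to a finite local ring, and let $\eta:\T\to A$ be an $\cO$-linear derivation. Suppose that the class of the cocycle
\[c(\gamma)=\eta(r(\gamma))\,r(\gamma)^{-1}\in\End(r_A),\qquad r_A=r\otimes_\T A,\]
is trivial at all places above $S$. Then there is a continuous $\cO[G]$-linear map $\nabla:M_Q\to M_Q\otimes_{R_Q}A$ with
\[\nabla(fm)=f\nabla(m)+m\otimes\eta(f)\qquad(f\in R_Q).\]
\end{thm}
\begin{proof}
Put $\Pi_A=\Hom_\T(A,\Pb)$, the dual of $M_Q\otimes_{R_Q}A$. For a homomorphism $a:\sT\to A$, let $[a]\in\Ext^1_{\Lambda[G]}(\Pi_A,\Pb)$ be the class of $\Pb\oplus\Pi_A$, with $t\in\sT$ acting by
\[t(y,\phi)=\big(t(y+\phi(a(t))),\ t\phi\big).\]
The class $[a]$ is $A$-linear in $a$. If $a$ has values in $\Z/p^s$, it is the cup product of $a$ with evaluation at $1$. From now on let
\[a(t)=\eta(\psi(t))/\psi(t).\]
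This homomorphism vanishes on the centre, where $\psi=\zeta$. We write $a=\sum_{w\in Q}a_w$ according to the factors of $\sT$, and put $a_{w^c}=a_w$.

A splitting of $[a]$ is a $G$-equivariant map $\nabla':\Pi_A\to\Pb$ with $\nabla'(f\phi)=f\nabla'(\phi)+\phi(\eta(f))$ for $f\in\psi(\sT)$. By density this identity then holds for all $f\in\T$, and the dual of $-\nabla'$ is the required map. So we must show that $[a]=0$.

\emph{Step 1: reduction to finite presentations.} The $A[G]$-module $\Pi_A$ is a filtered colimit of finitely presented modules. Compact open subgroups of $G$ are topologically finitely generated. So we may assume that the generators of each of these modules are fixed by a dense subgroup of some compact open subgroup. As $\Pb$ is smooth and admissible, the pullback of $[a]$ to such a module has only finitely many splittings. An inverse limit of non-empty finite sets is non-empty, so it is enough to show that all these pullbacks split.

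Let then $P_\bullet=[P_1\to P_0]$ be a complex of finite free $A[G]$-modules in degrees $-1$ and $0$, with a map $P_\bullet\to\Pi_A$. Put
\[\cE^j=\Ext^j_{\Lambda[G]}(P_\bullet,\Pb).\]
The group $\Ext^1_{\Lambda[G]}(H^0(P_\bullet),\Pb)$ injects into $\cE^1$. So it suffices to prove that $[a]=0$ in $\cE^1$.

\emph{Step 2: a global class.} The ring $\T$ acts on $\cE^j$ both through $\Pb$ and through $A$. These two actions agree, because they agree on $\Lambda$, a power of $\n$ kills $\cE^j$, and $\T=\psi(\Lambda)+\n^i\T$ for all $i$.

Consider the complex of smooth $\Gamma_F$-modules
\[\mathcal C=\Hom_{A[G]}\big(P_\bullet,R\Hom_\Lambda(r_A,\Hb)\big).\]
Since $\Lambda$ is noetherian, injective objects in our categories are injective $\Lambda$-modules. So the formation of $\mathcal C$ commutes with restriction to subgroups, and
\[H^j(\mathcal C)=\Ext^j_{\Lambda[G]}(r_A\otimes_AP_\bullet,\ r\otimes_\T\Pb)=\End(r_A)\otimes_A\cE^j .\]
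By the previous paragraph, $\Gamma_F$ acts by conjugation on the first factor.

The natural map $r_A\otimes_AP_\bullet\to\Hb$ is a class in $H^0(\Gamma_F,\mathcal C)$. Applying $h$ gives a class $x\in H^2(\Gamma_F,\mathcal C(1))$. We use the spectral sequence
\[H^i\big(\Gamma_F,\End(r_A)(1)\otimes_A\cE^j\big)\Longrightarrow H^{i+j}(\Gamma_F,\mathcal C(1)).\]
By (H1) and since $\mu_p\not\subset F$, the module $\End(\rbar)(1)$ has no trivial constituent. So the term with $(i,j)=(0,2)$ vanishes. Thus $x$ becomes zero when the Galois action is forgotten, and it has a leading term
\[\kappa\in H^1\big(\Gamma_F,\End(r_A)(1)\otimes_A\cE^1\big).\]
The class $\tr(c\cup\kappa)$ lies in $H^2(\Gamma_F,\cE^1(1))$, and $\Gamma_F$ acts trivially on $\cE^1$. Global reciprocity gives
\begin{equation}\label{sum}
\sum_w\mathrm{inv}_w\tr(c\cup\kappa)=0\quad\text{in }\cE^1 .
\end{equation}
The places above $S$ contribute zero by the hypothesis on $c$. At the other places outside $Q\cup Q^c$ both classes are unramified, by Lemma \ref{unram}. These places contribute zero as well.

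\emph{Step 3: the class $\kappa$ at $w\in Q\cup Q^c$.} By Proposition \ref{local}, the restriction of $x$ to $W_w$ is a sum of $n$ diagonal terms $x_i$. To compute $x_i$ we write
\[T_w\times W_w=T_w\times W',\qquad W'=\{(m_i(\gamma)^{-1},\gamma):\gamma\in W_w\}.\]
This change of splitting twists source and target by the same $\Lambda^*$-valued character, so it does not affect the complex of homomorphisms. Now $W'$ acts trivially on $r_i\otimes P_\bullet$ and on $\Hb_i$. The character $\theta_i^{\epsilon'}\chi$ becomes the product of $\theta_i^{\epsilon'}$ on $T_w$ and some character of $W'$.

Choosing $p^s$-th roots of its values shows that its Kummer boundary is the sum of three terms. The first is a class in $H^2(T_w,\mu_{p^s})$ and the second is a class in $H^2(W',\mu_{p^s})$. The third is the class in $H^1(W',H^1(T_w,\mu_{p^s}))$ given by the Kummer pairing
\[k_i(\gamma)(t)=\gamma\big(\theta_i(t)^{\epsilon'/p^s}\big)\big/\theta_i(t)^{\epsilon'/p^s}.\]
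The contribution of the first term to $x_i$ is inflated from the trivial subgroup of $W'$. It is zero, because $x$ vanishes when the Galois action is forgotten. The second term lies in the next step of the filtration. Restriction from $\Gamma_w$ to $W_w$ is injective on $H^1$. So, up to a universal sign, the restriction of $\kappa$ to $\Gamma_w$ is the cocycle
\[\gamma\longmapsto\diag\big([k_1(\gamma)],\dots,[k_n(\gamma)]\big).\]

\emph{Step 4: the local invariants.} The restriction of $c$ to $\Gamma_w$ is cohomologous to $\diag(c_1,\dots,c_n)$, where $c_i=\eta(r_i)/r_i=a\circ m_i$. The invariant of the cup product of $c_i$ with the Kummer class of $y\in\Q_\ell^*$ is, up to a universal sign,
\[c_i(\Art y)=\epsilon\,a(\alpha_i(y)).\]
Up to a sign independent of $w$, the term at $w$ in (\ref{sum}) is therefore the class of the homomorphism
\[T_w\to A,\qquad t\longmapsto a\Big(\prod_i\alpha_i(\theta_i(t))\Big)=n\,a(t).\]
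The equality holds because the product is $t^n$ times a central element. So this term is $\pm n[a_w]$, with the same sign at $w$ and at $w^c$. Equation (\ref{sum}) now reads $2n[a]=0$. As $p\nmid2n$, the theorem is proved.
\end{proof}

\subsection{Passing to the patched module}\label{limit}
For $w$ above $S$, let $\rho_w:\Gamma_w\to\GL_n(R_\infty)$ be the universal local lift.

\begin{thm}\label{nabla}
Let $\xi$ be a continuous $\cO$-linear derivation of $R_\infty$ such that each cocycle $\xi(\rho_w)\rho_w^{-1}$ is a coboundary. Then there is a continuous $\cO[G]$-linear map $\nabla:M_\infty\to M_\infty$ with
\[\nabla(fm)=f\nabla(m)+\xi(f)m\qquad(f\in R_\infty,\ m\in M_\infty).\]
\end{thm}
\begin{proof}
Fix $j\geq1$ and put $A=R_\infty/\m_\infty^j$. By Corollary \ref{flat}, $R_\infty$ acts faithfully on $M_\infty$. By Chevalley's lemma, some finite quotient $(M_\infty/\m_\infty^{j'})_K$ has its annihilator inside $\m_\infty^{j+1}$. For all $s$ in a set of the ultrafilter, this module is a quotient of $M_{Q_s}^\square/p^s$. For such $s$, the projection $R_\infty\to A$ and the derivation $\xi:R_\infty\to A$ both factor through $\T^\square=\T\otimes_{R_{Q_s}}R_{Q_s}^\square$.

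Their restrictions to $\T$ satisfy the hypothesis of Theorem \ref{reciprocity}. We extend the resulting map to $M_{Q_s}^\square$ by the Leibniz rule in the framing variables. For each compact open subgroup $K\subset G$ it induces a map
\[(M_{Q_s}^\square/\m_\infty^{j+1})_K\longrightarrow(M_{Q_s}^\square/\m_\infty^j)_K .\]
Take the limit along the ultrafilter and then over $K$. This gives a $G$-equivariant map $M_\infty\to M_\infty/\m_\infty^j$ which satisfies the Leibniz rule. For each $j$ the maps with these properties form a non-empty profinite set. Any element of the inverse limit of these sets is a map $\nabla$ as required.
\end{proof}

\section{Consequences for Hecke eigenspaces}

For each $v$ we fix a decomposition $\rbar|_{\Gamma_v}=\bigoplus_i\rbar_{v,i}$, possibly with a single term, and a basis adapted to it. Let $\cZ$ be the product over $v$ of the sets (\ref{zonotope}), formed with $d=[F_v:\Q_p]$. Let $N$ be its cardinality, and let $\overline N$ be the cardinality of its reduction modulo $p$. In (\ref{zonotope}) the $i$-th coordinate ranges over an interval of length $d\,n_i(n-n_i)$. So $\overline N=N$ if $p>[F_v:\Q_p]\,n^2/4$ for all $v$.

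Let $t=(t_v)$ be a tuple of block scalar matrices, with entries $t_{v,i}\in\cO$. Conjugation by $1+\varepsilon t_v$ over the dual numbers defines a derivation of $R_v$. Let $\xi$ be the derivation of $R_\infty$ which extends these and kills the other $R_w$ and the remaining variables. Theorem \ref{nabla} provides an operator $\nabla$ over $\xi$.

Let $I\subset R_\infty$ be the ideal generated by the entries of the $\rho_v(\gamma)$ outside the diagonal blocks. Then $\xi(R_\infty)\subset I\subset\m_\infty$. Hence $\nabla$ induces an $(R_\infty/I)[G]$-linear endomorphism of $M^0=M_\infty/IM_\infty$.

Let $K\subset G$ be an open pro-$p$ subgroup, and let $f\in\cO[X]$ be a monic lift of the characteristic polynomial of $\nabla$ on the finite-dimensional space $(M^0/\m_\infty)_K$. Then $f(\nabla)$ is topologically nilpotent on $M^0$. So after enlarging $k$ we get a finite decomposition of $R_\infty[G]$-modules
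\begin{equation}\label{decomp}
M^0=\bigoplus_{\lambda\in k}M^0_\lambda ,
\end{equation}
where $\nabla-\tilde\lambda$ is topologically nilpotent on $M^0_\lambda$ for any lift $\tilde\lambda\in\cO$ of $\lambda$. By Nakayama's lemma, each non-zero $M_\lambda^0$ gives a non-zero direct summand of $\pi$. The next proposition shows that there are many.

\begin{prop}\label{eigenvalues}
Let $\sigma$ be as in Proposition \ref{patch}(4). Let $x$ be a homomorphism from $R_\infty$ onto $\cO$ or $k$, with kernel $\p\supset I+J_\sigma$, and let $k(x)$ be the fraction field of its image. Suppose that $R_\infty/J_\sigma$ is regular at $\p$ and that $M_\infty(\sigma)_\p\ne0$. Let $\mu_1,\dots,\mu_c$ be the eigenvalues of $\xi$ on $J_\sigma\otimes k(x)$. Then, after a finite extension of scalars, there is a $\lambda_0\in k(x)$ such that
\[\nabla-\lambda_0-\sum_{j\in\Sigma}\mu_j\]
is not bijective on $M_\infty\otimes_{R_\infty}k(x)$, for every subset $\Sigma\subset\{1,\dots,c\}$.
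\end{prop}
\begin{proof}
The potentially crystalline lifting rings are stable under conjugation by block scalar matrices, so $\xi(J_\sigma)\subset J_\sigma$.

Let $\mathcal K_\bullet$ be the Koszul complex of a regular sequence generating $\p$. As $\xi(\p)\subset\p$, we can extend $\xi$ to a derivation of the differential graded algebra $\mathcal K_\bullet$. Together with $\nabla$, this gives an endomorphism of $\mathcal K_\bullet\otimes M_\infty$ which lifts the action of $\nabla$ on $M_\infty/\p$.

By Corollary \ref{flat}, the complex $\mathcal K_\bullet\otimes M_\infty$ is a resolution of $M_\infty/\p$. By Proposition \ref{patch}(3), its terms are projective among compact $\cO[[K_p]]$-modules with the given central character. So the left derived functors of $(\,\cdot\,\otimes\sigma)_{K_p}$, evaluated on $M_\infty/\p$, are
\[H_j(\mathcal K_\bullet\otimes M_\infty(\sigma))=\mathrm{Tor}_j^{R_\infty}(R_\infty/\p,M_\infty(\sigma)),\]
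compatibly with $\nabla$.

The module $M_\infty(\sigma)_\p$ is maximal Cohen--Macaulay over a regular local ring, so it is free. The ideal $J_\sigma$ is generated at $\p$ by a regular sequence. Therefore multiplication gives an isomorphism
\[\mathrm{Tor}_j^{R_\infty}(k(x),M_\infty(\sigma))\cong{\textstyle\bigwedge^j}\big(J_\sigma\otimes k(x)\big)\otimes\big(M_\infty(\sigma)\otimes k(x)\big).\]
On the right $\nabla$ acts by the Leibniz rule. Let $\lambda_0$ be an eigenvalue on the last factor. Then each $\lambda_0+\sum_{j\in\Sigma}\mu_j$ is an eigenvalue on one of these groups. An operator which is bijective on $M_\infty\otimes k(x)$ is bijective on them too, and the proposition follows.
\end{proof}

Suppose that $B_v$ is split for all $v$. Our last hypothesis is the following.
\begin{itemize}
\item[(H3)] There is a cohomological automorphic representation of $\bG$ of level $U^pK_p$, congruent to $\m$ and with $p$-adic central character $\zeta$, whose Galois representation $\rho_0$ has the following property. For each $v$, the restriction $\rho_0|_{\Gamma_v}$ lies on the same irreducible component of its crystalline lifting ring as a direct sum of lifts of the $\rbar_{v,i}$.
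\end{itemize}
The condition at $v$ holds if $\rho_0|_{\Gamma_v}$ is itself such a direct sum. It also holds whenever $F_v$ is unramified and the weights of $\rho_0$ are in the Fontaine--Laffaille range. In that case the lifting ring is formally smooth and each $\rbar_{v,i}$ has a Fontaine--Laffaille lift \cite[\S2.4.1]{CHT}. An unramified twist adjusts the determinant of their sum.

\begin{thm}\label{mainthm}
Assume {\rm(H1)--(H3)}. Then $\pi\otimes_k\Fpbar$ has length at least $N$, and it is a direct sum of $\overline N$ non-zero subrepresentations.
\end{thm}
\begin{proof}
Let $\sigma$ correspond to the weight of $\rho_0$. By Proposition \ref{patch}(4), the support of $M_\infty(\sigma)$ is a union of irreducible components of $\mathrm{Spec}(R_\infty/J_\sigma)$. By (H3) it contains a point $x:R_\infty\to\cO$ at which each local representation is a direct sum $\rho_{x,v}=\bigoplus_i\rho_{v,i}$. The ring $(R_\infty/J_\sigma)[1/p]$ is regular \cite{Ki}, so Proposition \ref{eigenvalues} applies to $x$.

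The space $J_\sigma\otimes k(x)$ is dual to the normal space
\[\bigoplus_vH^1(F_v,\ad^0\rho_{x,v})\big/H^1_f(F_v,\ad^0\rho_{x,v}),\]
on which $\xi$ acts through $\ad(t)$. Let $W=\Hom(\rho_{v,j},\rho_{v,i})$ with $i\ne j$, so that $\ad(t)$ acts on $W$ by $t_{v,i}-t_{v,j}$. By (H2) we have $H^2(F_v,W)=0$. The formulas of Tate and of Bloch and Kato then give
\[\dim_EH^1(F_v,W)/H^1_f(F_v,W)=\dim_E\mathrm{Fil}^0D_{\mathrm{dR}}(W).\]
The Hodge--Tate weights of $\rho_{x,v}$ are distinct at each embedding, so $0$ is not a weight of $W$. Hence these dimensions for $W$ and for its dual add up to
\[[F_v:\Q_p]\,\dim\rho_{v,i}\,\dim\rho_{v,j}.\]
On the diagonal blocks $\ad(t)$ is zero. Changing the sign of one $\mu_j$ only translates the set of subset sums. So the subset sums in Proposition \ref{eigenvalues} form a translate of $\{\langle\mu,t\rangle:\mu\in\cZ\}$.

We choose $t$ so that the reductions of the $t_{v,i}$ are linearly independent over $\F_p$. We obtain distinct elements $\lambda_1,\dots,\lambda_N\in E$ such that $\nabla-\lambda_i$ is not bijective on $V=(M_\infty/\p)[1/p]$. They are integral, because $\nabla$ preserves $M_\infty/\p$, and they have $\overline N$ distinct reductions. If the summand of (\ref{decomp}) indexed by the reduction of $\lambda_i$ were zero, then $\nabla-\lambda_i$ would be bijective on $M^0$, and so on $V$. Thus at least $\overline N$ summands are non-zero. This proves the second assertion.

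For the first assertion, note that $V$ is a noetherian module over $\cO[[K_p]][1/p]$. So none of the $\nabla-\lambda_i$ is surjective on it. By the Chinese remainder theorem, the $G$-stable submodules
\[V_i=(\nabla-\lambda_1)\cdots(\nabla-\lambda_i)V\qquad(0\le i\le N)\]
decrease strictly. The module $M_\infty/\p$ is $\cO$-flat by Corollary \ref{flat}. Its intersections with the $V_i$ form a filtration whose successive quotients are non-zero and $\cO$-flat. Reducing modulo $\varpi$ gives a chain of closed $G$-stable submodules of $\pi^\vee$ with $N$ non-zero successive quotients.
\end{proof}

\begin{cor}\label{banach}
Assume {\rm(H1)--(H3)}. Let $y:R\to\cO$ be a point such that each $\rho_y|_{\Gamma_v}$ has a direct sum decomposition lifting the given one. Then, after a finite extension of $E$, the Banach space representation $\Hom_{\mathrm{cont}}(M\otimes_{R,y}\cO,E)$ is a direct sum of $\overline N$ non-zero closed subrepresentations.
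\end{cor}
\begin{proof}
For suitable framings $y$ defines a point of $R_\infty/I$, and $M\otimes_{R,y}\cO=M^0\otimes_{R_\infty,y}\cO$. By Corollary \ref{flat}, each non-zero $M^0_\lambda$ is flat over $R_\infty/I$ with non-zero special fibre. So its fibre at $y$ is non-zero and has no $p$-torsion.
\end{proof}

We now turn to the Jacquet--Langlands side. Let $n=2$ and $\cO=W(k)$. Suppose that $p$ is inert in $F^+$, so that $F_v$ is unramified of degree $d=\delta$, and that $D=B_v^{\mathrm{op}}$ is a division algebra. Let $\sigma:\cO_D^*\to\cO^*$ be a tame character which does not factor through the reduced norm. We extend it trivially to $K_p$ and assume that it agrees with $\zeta$ on the centre. It corresponds to a cuspidal type for $\GL_2(F_v)$.

\begin{thm}\label{quat}
Assume {\rm(H1)} and {\rm(H2)}. Suppose that $\rbar|_{\Gamma_v}$ is a sum of two characters and is generic in the sense of \cite{EGS}. Suppose that the reduction of $\sigma$ occurs in $\pi$, and that at most two Serre weights of $\rbar|_{\Gamma_v}$ occur in the reduction of the cuspidal type. Then $\pi\otimes_k\Fpbar$ is a direct sum of $\min(d,p)$ non-zero subrepresentations.
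\end{thm}
\begin{proof}
Let $J\subset R_v$ be the ideal generating $J_\sigma$. By \cite[Theorem 7.2.1]{EGS}, the ring $R_v/J$ is a power series ring over $\cO$ or over $\cO[[X,Y]]/(XY-p)$. Moreover the components of its special fibre are special fibres of Fontaine--Laffaille lifting rings. In particular $R_v/J$ is regular. So Proposition \ref{eigenvalues} applies at the closed point, and $J\otimes k$ is a subspace of $\m_v/\m_v^2$, where $\m_v$ is the maximal ideal of $R_v$. Its dimension is
\[\dim R_v-\dim R_v/J=(4+3d)-(4+d)=2d .\]

Take $t=\diag(1,0)$. The eigenvalues of $\xi$ on $\m_v/\m_v^2$ are $0$ and $\pm1$. The kernel of $\xi$ is spanned by $p$ and by the directions dual to the diagonal lifts, so it has dimension
\[1+\dim\Hom(\Gamma_v,k)=d+2 .\]
Twisting the two characters by mutually inverse unramified characters preserves the Fontaine--Laffaille condition. This gives a diagonal tangent vector of $R_v/J$, so $J\otimes k$ does not contain the whole kernel of $\xi$.

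Hence at least $2d-(d+1)=d-1$ of the eigenvalues of $\xi$ on $J\otimes k$ are $\pm1$. Their subset sums include $d$ consecutive integers. So at least $\min(d,p)$ summands of (\ref{decomp}) are non-zero.
\end{proof}

\begin{rem}\label{compare}
We check that $N$ is the length predicted in \cite[\S1.2]{BHH2} for a semisimple local representation. There the constituents are indexed by the characters by which the centre of $\prod_i\GL_{n_i}$ acts on
\[\Big(\bigotimes_{j=1}^{n-1}{\textstyle\bigwedge^j}\mathrm{Std}\Big)^{\otimes d}.\]
Let $\theta=(n-1,\dots,1,0)$, and let $V_\theta$ be the irreducible representation of this highest weight in characteristic zero. The representation above and $V_\theta^{\otimes d}$ have the same set of weights, namely that of $V_{d\theta}$. The character of $V_\theta^{\otimes d}$ is $\prod_{a<b}(x_a+x_b)^d$. On the centre of $\prod_i\GL_{n_i}$ it becomes a monomial times $\prod_{i<j}(x_i+x_j)^{dn_in_j}$, up to a constant. The exponents of this polynomial form a translate of $\cZ$. So in the multiplicity one case the conjecture predicts that the $N$ summands of Theorem \ref{mainthm} are irreducible.
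\end{rem}

\end{document}
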